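\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dH}{d_{\mathcal H}}
\newcommand{\bpsi}{\overline{\psi}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Ginzburg--Landau vortices and the mean-field free boundary]{Optimal convergence of the Ginzburg--Landau vortex set and of its bulk free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

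\begin{abstract}
For global minimizers of the two-dimensional Ginzburg--Landau energy in the mixed phase, the normalized vorticity is known to converge to a uniform measure on the contact set of an obstacle problem. We show that no vortex stays away from this set. If the free boundary is regular, as it is for convex samples and for strong fields, the Hausdorff distance between the vortices and the contact set has exactly the order of the intervortex spacing. In that case we also locate the edge of the vortex region to the same precision, and we determine the induced field pointwise up to a bounded error.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be smooth, bounded and simply connected, let $0<\ep\le\frac12$, and let $H>0$ be the applied field. Let $(u,A)\in H^1(\Omega;\mathbb C)\times H^1(\Omega;\R^2)$ be a global minimizer of the Ginzburg--Landau energy
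\[
G(u,A):=E(u,A)+\frac12\int_\Omega(\curl A-H)^2,
\]
where, with $\nabla_A=\nabla-iA$,
\[
E(u,A):=\int_\Omega e(u,A),\qquad e(u,A):=\frac12|\nabla_Au|^2+\frac{(1-|u|^2)^2}{4\ep^2}.
\]
The induced field is $h:=\curl A$, and the vortex set is $Z:=\{x\in\overline\Omega:u(x)=0\}$.

The mean-field model for this problem is an obstacle problem. For $t\in(0,1)$ let $w_t$ solve
\begin{equation}\label{e.obstacle}
w_t\ge0\ \text{ and }\ \Delta w_t=(w_t+1-t)\mathbf 1_{\{w_t>0\}}\ \text{ in }\Omega,\qquad w_t=t\ \text{ on }\partial\Omega .
\end{equation}
Equivalently, $t-w_t$ is the largest function $f\le t$ with $-\Delta f+f\le1$ in $\Omega$ and $f\le0$ on $\partial\Omega$. We write $\Lambda_t:=\{w_t=0\}$ for the contact set and $\Gamma_t:=\partial\Lambda_t$ for the free boundary. There is $\lambda_\Omega>\frac12$ such that $\Lambda_t\neq\emptyset$ exactly when $t\le1/(2\lambda_\Omega)$, and $\lambda_\Omega|\log\ep|$ is the leading term of the first critical field. Sandier and Serfaty \cite{SS00} proved that if $H/|\log\ep|\to\lambda\in[\lambda_\Omega,\infty)$ and $t=1/(2\lambda)$, then the vorticity divided by $H$ converges to $(1-t)\mathbf 1_{\Lambda_t}$.

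This suggests that $\Gamma_t$ separates a region filled with vortices from a region that has none. Convergence of the normalized vorticity does not give such a statement, because it ignores any $o(H)$ vortices. To our knowledge it has remained open whether the set $Z$ converges to $\Lambda_t$, with or without a rate. We answer this question for regular free boundaries and find the optimal rate. Our starting point is the method of Abedin and Feldman \cite{AF} for a membrane that touches a rough obstacle only near its peaks.

We fix $\lambda_0>\frac12$ and consider the fields
\begin{equation}\label{e.range}
\lambda_0|\log\ep|\le H\le b_0\ep^{-2},
\end{equation}
where $b_0$ is a small constant. If $\lambda_0<\lambda_\Omega$, this range starts below the first critical field. It ends at a fixed fraction of the second one.

\begin{definition}
The \emph{minimal length scale} and the \emph{corrected obstacle height} are
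\[
\ell:=H^{-1/2}\qquad\text{and}\qquad\Theta:=\tfrac12\log(\ell/\ep).
\]
Unless stated otherwise, $t:=\Theta/H$. The \emph{mean field} is $h_0:=H(1-t+w_t)$.
\end{definition}

A finite set has no useful boundary, so we thicken $Z$ at the minimal length scale.

\begin{definition}
For $K\ge1$ the \emph{bulk vortex region} is $\tilde\Lambda_K:=\{x\in\R^2:\dist(x,Z)\le K\ell\}$, and the \emph{bulk free boundary} is $\tilde\Gamma_K:=\partial\tilde\Lambda_K$.
\end{definition}

Our regularity hypothesis concerns only the classical problem \eqref{e.obstacle}.

\begin{definition}
Let $\eta\in(0,1]$. A value $t\in(0,1)$ is \emph{$\eta$-regular} if $\Lambda_t\ne\emptyset$ and
\begin{enumerate}[label=(R\arabic*)]
\item $w_t(x)\ge\eta\dist(x,\Lambda_t)^2$ for all $x\in\Omega$;
\item every point of $\Lambda_t$ is the vertex of a circular sector of radius $\eta$ and opening angle $\eta$ that is contained in $\Lambda_t$.
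\end{enumerate}
\end{definition}

We denote the Hausdorff distance by $\dH$.

\begin{theorem}\label{t.main}
There are $b_0>0$ and $C\ge1$, depending only on $\Omega$, $\lambda_0$ and $\eta$, with the following property. If \eqref{e.range} holds and $t=\Theta/H$ is $\eta$-regular, then every global minimizer satisfies
\begin{equation}\label{e.main1}
C^{-1}\ell\le\dH(Z,\Lambda_t)\le C\ell,\qquad \dH(\tilde\Gamma_K,\Gamma_t)\le CK\ell\quad\text{for all }K\ge C,
\end{equation}
and
\begin{equation}\label{e.main2}
\Big|h(x)-h_0(x)-\log_+\frac{\ell}{\ep+\dist(x,Z)}\Big|\le C\quad\text{for all }x\in\Omega .
\end{equation}
\end{theorem}

The next statement says when the hypothesis holds, and what remains true without it.

\begin{corollary}\label{c.main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There are $\lambda_1$, $b_0$ and $C$, depending only on $\Omega$, such that \eqref{e.main1} and \eqref{e.main2} hold whenever $\lambda_1|\log\ep|\le H\le b_0\ep^{-2}$.
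\item Let $H=\lambda|\log\ep|$ with $\lambda>\lambda_\Omega$, and put $t_0=1/(2\lambda)$. Assume that $\Omega$ is convex or, more generally, that every point of $\Gamma_{t_0}$ is a regular free boundary point \cite{Caf}. Then Theorem \ref{t.main} applies for small $\ep$, and \eqref{e.main1} also holds with $t_0$ in place of $t$. In particular
\[
C^{-1}|\log\ep|^{-1/2}\le\dH(Z,\Lambda_{t_0})\le C|\log\ep|^{-1/2}.
\]
\item Let $H/|\log\ep|\to\lambda\in(\frac12,\infty)$ and $t_0=1/(2\lambda)$, with no assumption on $\Gamma_{t_0}$. Any given neighborhood of $\Lambda_{t_0}$ contains $Z$ for small $\ep$, and any given disc in $\Lambda_{t_0}$ meets $Z$ for small $\ep$.
\end{enumerate}
\end{corollary}

In Section \ref{s.gradient} we estimate the supercurrent and count the vortices. In case (ii) their number is $(H-\Theta)|\Lambda_t|/2\pi+O(1)$.

\begin{remark}
The correction of the obstacle is necessary in \eqref{e.main2}: replacing $\Theta$ by $\frac12|\log\ep|$ lowers the value of $h_0$ on the contact set by $\frac14\log H$. We do not obtain a rate when the free boundary has singular points, which is the case for $\lambda=\lambda_\Omega$.
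\end{remark}

\subsection{Literature}
A mean-field model for vortices was derived formally in \cite{CRS}. Its justification for minimizers is due to Sandier and Serfaty \cite{SS00}. Their monograph \cite{SSbook} also treats $|\log\ep|\ll H\ll\ep^{-2}$, and it locates the individual vortices when $H$ is so close to the first critical field that their number stays bounded. The finest description we know for a diverging number of vortices is \cite{SS12}. There the energy is expanded to the next order, and blow-ups at scale $\ell$ around almost every center are shown to minimize a renormalized energy. These statements are averaged over the sample, so they allow exceptional vortices and exceptional holes.

The closest results on every vortex of a large configuration are those of Contreras and Jerrard \cite{CJ}. For $H\le c\ep^{-1/4}$ they construct local minimizers with a prescribed number of vortices, lying near almost minimizers of a reduced energy. Using an obstacle problem, they show that these points stay $cH^{-1/4}$ away from $\partial\Omega$ and $c\ell$ away from each other. They do not treat global minimizers. For minimizers of the Coulomb energy of point charges, equidistribution at the microscopic scale was proved by Rota Nodari and Serfaty \cite{RNS}.

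From \cite{AF} we take the notion of bulk free boundary and the plan of the proof. One corrects the obstacle by the height of a corrector, proves an $L^\infty$ estimate (here for $h/H$) of the order of the square of the minimal length scale, and converts it into a distance by quadratic non-degeneracy. In \cite{AF} the obstacle is given and the solution is a minimal supersolution. Here $h$ is subject to no constraint, and the inequality $|h-H|\le\Theta+C$ that plays the role of the obstacle must be extracted from minimality. This is the main step, Proposition \ref{p.screen}. We insert one vortex and absorb its flux by displacing the configuration inside a sector of $\Lambda_t$.

Several tools come from elsewhere. The product formula \eqref{e.split} is of the type introduced by Lassoued and Mironescu \cite{LM}. The preparatory Lemma \ref{l.scale} adapts an argument of Lieb for point charges, for which see \cite{RNS,CJ}. Deformations that are translations near the vortices appear in \cite{SS04}, and the proof of Lemma \ref{l.regular} uses Caffarelli's directional monotonicity \cite{Caf}.

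\section{Vortex Cores and the Corrector}\label{s.corrector}

This section is preparatory. We build a corrector that removes the logarithmic peaks of $h$, and we make no use of (R1) or (R2). Throughout the paper \eqref{e.range} is in force. The constants $c$, $C$ and $O(1)$ depend only on $\Omega$ and $\lambda_0$, and also on $\eta$ where regularity is assumed. We decrease $b_0$ finitely many times. This makes $\ep$, $\ell$ and $\ep/\ell=e^{-2\Theta}$ as small as we wish. Note that $t\le1/(2\lambda_0)<1$.

Put $\rho=|u|$, $j(u,A)=\langle iu,\nabla_Au\rangle$, $j=j(u,A)$ and $X^\perp=(-X_2,X_1)$. In the Coulomb gauge a minimizer is smooth on $\overline\Omega$, satisfies $\rho\le1$, and solves
\begin{equation}\label{e.GL}
-\nabla_A^2u=\ep^{-2}u(1-\rho^2),\quad j=-\nabla^\perp h\ \text{ in }\Omega,\qquad \nu\cdot\nabla_Au=0,\quad h=H\ \text{ on }\partial\Omega;
\end{equation}
see \cite[Chapter 3]{SSbook}. We work with
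\[
\psi:=H-h,\qquad \mu:=-\Delta h+h=2\langle i\partial_1^Au,\partial_2^Au\rangle+(1-\rho^2)h,
\]
and extend $\psi$ by zero outside $\Omega$. Since $j=\nabla^\perp\psi$, every bounded vector field $Y$ with bounded curl satisfies
\begin{equation}\label{e.parts}
\int_\Omega j\cdot Y=-\int_\Omega\psi\curl Y .
\end{equation}
Away from $Z$ the field $\rho^{-2}j+A$ is the gradient of the local phase of $u$, and \eqref{e.GL} gives
\begin{equation}\label{e.polar}
\dv(\rho^{-2}\nabla h)=h,\qquad -\Delta(1-\rho)+\ep^{-2}\rho(1+\rho)(1-\rho)=\rho^{-3}|\nabla h|^2 .
\end{equation}

We use the following theorem of Shafrir, Mironescu and Sandier \cite{Sha,Mir,San}. \emph{Let $U:\R^2\to\mathbb C$ minimize $\int\frac12|\nabla U|^2+\frac14(1-|U|^2)^2$ under compactly supported perturbations. Then $U$ is a unimodular constant or, up to translation, a constant phase and conjugation, the radial vortex $f(|y|)y/|y|$.} The profile $f$ increases from $0$ to $1$, has bounded derivative, and satisfies $f'(0)>0$.

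\begin{lemma}\label{l.cores}
For each $\gamma\in(0,\frac12]$ there is $K_\gamma$ such that the following holds for any given $L$, once $b_0$ is small enough. We have $|\nabla_Au|\le C/\ep$, and $\rho\ge1-\gamma$ wherever $\dist(\cdot,Z)\ge K_\gamma\ep$. Each $a\in Z$ has degree $n_a=\pm1$ and lies at distance at least $L\ep$ from $\partial\Omega$ and from the other zeros.
\end{lemma}

\begin{proof}
Consider a sequence of minimizers with $\ep^2H\to0$, and points $x_\ep\in\overline\Omega$. Testing \eqref{e.GL} with $u$ gives $\|\nabla_Au\|_{L^2}\le C/\ep$, so $\|\psi\|_{H^1}\le C/\ep$. Hence in the Coulomb gauge $A=HA_0+A'$, with $A_0$ a fixed smooth field and $\|A'\|_{W^{1,4}}\le C/\ep$. Set
\[
\hat u(y)=e^{-i\ep A(x_\ep)\cdot y}u(x_\ep+\ep y),\qquad\hat A(y)=\ep\big(A(x_\ep+\ep y)-A(x_\ep)\big).
\]
The field $\hat A$ is divergence free and is $O(\ep^2H+\ep^{1/2})$ in $W^{1,4}_{\rm loc}$. So $\hat u$ is bounded in $W^{2,4}_{\rm loc}$ up to the boundary. A subsequence converges in $C^1_{\rm loc}$ to a map $U$ on the plane or on a half-plane.

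The limit is minimizing under perturbations with bounded support, and these need not vanish on the edge of the half-plane. In the half-plane case the even reflection of $U$ is therefore an entire minimizer. It is a unimodular constant, because a radial vortex is not even across any line. Thus $U$ is either a unimodular constant or a radial vortex on the whole plane. A radial vortex has bounded gradient, a single nondegenerate zero, and modulus tending to $1$ at infinity. Each assertion now follows by contradiction.
\end{proof}

In particular $\psi$ and $\rho$ are $C/\ep$-Lipschitz. Our competitors are built by multiplication. For Lipschitz $v:\Omega\to\mathbb C$ and a bounded vector field $F$,
\[
|\nabla_{A+F}(uv)|^2=|v|^2|\nabla_Au|^2+\rho^2|\nabla_Fv|^2+\tfrac12\nabla\rho^2\cdot\nabla(|v|^2-1)+2j\cdot j(v,F).
\]
Integrate the third term by parts, using $\frac12\Delta\rho^2=|\nabla_Au|^2-\ep^{-2}\rho^2(1-\rho^2)$ and $\partial_\nu\rho^2=0$. Adding the potential term, we obtain
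\begin{equation}\label{e.split}
\begin{aligned}
E(uv,A+F)-E(u,A)&=\int_\Omega\frac{\rho^2}2|\nabla_Fv|^2+\frac{\rho^4(1-|v|^2)^2}{4\ep^2}+j\cdot j(v,F)\\
&\le E(v,F)+\int_\Omega j\cdot j(v,F).
\end{aligned}
\end{equation}

\begin{lemma}\label{l.pair}
For all $x,y\in\R^2$,
\begin{align}
|\psi(x)-\psi(y)|&\le\log(1+|x-y|/\ep)+C,\label{e.pair}\\
|\psi(x)|&\le\tfrac12\log(1+\dist(x,\partial\Omega)/\ep)+C.\label{e.single}
\end{align}
In particular $cH\le h\le CH$.
\end{lemma}

\begin{proof}
By the Lipschitz bound we may assume $|x-y|\ge4\ep$. Let $v_x(z)=(z-x)/\max(\ep,|z-x|)$ and $v=v_x\overline{v_y}$. On each of the discs of radius $|x-y|/2$ about $x$ and $y$, the energy of $v$ is at most $\pi\log(|x-y|/\ep)+C$. Outside them $|\nabla v|=|x-y|/(|z-x||z-y|)$, and the energy is $O(1)$. The function $\curl j(v,0)$ is $O(\ep^{-2})$ and is supported in $B_\ep(x)\cup B_\ep(y)$, with integrals $2\pi$ and $-2\pi$ on these discs. Minimality, \eqref{e.split} and \eqref{e.parts} give
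\[
2\pi(\psi(x)-\psi(y))\le E(v,0)+C.
\]
The same holds with $x$ and $y$ exchanged, which proves \eqref{e.pair}.

For \eqref{e.single}, choose $y$ with $4\ep\le|x-y|\le C(\ep+\dist(x,\partial\Omega))$ and $\dist(y,\Omega)\ge c|x-y|$. Then $\psi(y)=0$, and only one of the two logarithms contributes to $E(v,0)$. The bounds on $h$ follow since $|\psi|\le H/(2\lambda_0)+C$.
\end{proof}

Define the local length scale and the associated small parameter by
\[
r(x):=\min\{\ell,\ \ep+\dist(x,Z)\},\qquad s(x):=\ep/r(x).
\]

\begin{lemma}\label{l.decay}
In $\Omega$ we have
\[
\ep|\nabla h|\le Cs^{5/6},\qquad 1-\rho+\ep|\nabla\rho|\le Cs^{5/3},\qquad|\mu|\le Cs^{1/2}r^{-2}.
\]
\end{lemma}

\begin{proof}
Fix $\gamma$ so small that local $W^{1,20}$ estimates, in the interior and at a Dirichlet boundary, hold for $\dv(\rho^{-2}\nabla\,\cdot)$ wherever $\rho\ge1-\gamma$. This is possible by perturbation from the Laplacian \cite{Mey}. Fix $x$ and write $r=r(x)$ and $s=s(x)$. If $s\ge c$, the claims follow from Lemma \ref{l.cores}. So let $s$ be small. All discs below are intersected with $\Omega$.

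In $B_{r/2}(x)$ we have $\rho\ge1-\gamma$ and $|h|\le Cr^{-2}$, and by \eqref{e.pair} the oscillation of $h$ is at most $C\log(1/s)$. The first equation in \eqref{e.polar} gives
\[
\|\nabla h\|_{L^{20}(B_{r/4}(x))}\le Cr^{-9/10}\log(1/s).
\]
The coefficient $\rho^{-2}$ is $C/\ep$-Lipschitz, so gradient estimates on discs of radius $\ep$ yield
\[
\ep|\nabla h|\le Cs^{9/10}\log(1/s)+Cs^2\le Cs^{5/6}\quad\text{in }B_{r/8}(x).
\]
In this disc $q=1-\rho$ solves $-\Delta q+Vq=O(\ep^{-2}s^{5/3})$, with $\frac34\le\ep^2V\le2$ and $\partial_\nu q=0$ on $\partial\Omega$. Test the equation with $q\,(e^{-|z-x|/4\ep}-e^{-r/32\ep})_+^2$. The gradient of the weight is absorbed by $V$ up to an exponentially small term, and we find $\int_{B_{2\ep}(x)}q^2\le C\ep^2s^{10/3}$. Elliptic estimates at scale $\ep$ then give $q(x)+\ep|\nabla q(x)|\le Cs^{5/3}$. Finally, by \eqref{e.polar},
\[
|\mu|=\big|(1-\rho^2)h-2\rho^{-1}\nabla\rho\cdot\nabla h\big|\le C\ep^{-2}s^{5/2}=Cs^{1/2}r^{-2}.\qedhere
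\]
\end{proof}

Let $\delta$ be the smallest among $\ell$, the distances between distinct zeros, and the distances from the zeros to $\partial\Omega$. By Lemma \ref{l.cores} we may take $\delta/\ep$ as large as we wish. The discs $D_a:=B_{\delta/2}(a)$, $a\in Z$, are disjoint, and $r(x)=\ep+|x-a|$ in $D_a$. Take cut-off functions $\zeta_a$ that equal $1$ on $B_{\delta/8}(a)$, are supported in $B_{\delta/4}(a)$, and satisfy $|\nabla^k\zeta_a|\le C\delta^{-k}$ for $k\le2$. The \emph{corrector} and the \emph{corrected field} are
\[
\chi:=\sum_{a\in Z}\zeta_ag_a\quad\text{and}\quad\bpsi:=\psi+\chi,\qquad\text{where }\ g_a(x):=\frac1{2\pi}\int_{D_a}\log\frac{\delta}{|x-y|}\,\mu(y)\,dy.
\]

\begin{lemma}\label{l.corrector}
We have $\chi=n_a\log(\delta/r)+O(1)$ in $D_a$. Moreover $|\nabla\chi|\le C/r$ and $|\Delta\bpsi|\le C\delta^{-2}$ in $\Omega$.
\end{lemma}

\begin{proof}
Since $\mu=\curl(j+A)$, Stokes' formula and Lemma \ref{l.decay} give
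\begin{equation}\label{e.mass}
\int_{D_a}\mu=2\pi n_a+\oint_{\partial D_a}(1-\rho^{-2})j=2\pi n_a+O\big((\ep/\delta)^{3/2}\big).
\end{equation}
Let $x\in D_a$, and recall that $|\mu(y)|\le C\ep^{1/2}(\ep+|y-a|)^{-5/2}$ in $D_a$. If $|x-y|\le r(x)/2$, then $|\mu(y)|\le Cr(x)^{-2}$. Otherwise $\frac12\le|x-y|/r(x)\le1+|y-a|/\ep$. Splitting the integrals accordingly,
\[
\int_{D_a}\Big|\log\frac{r(x)}{|x-y|}\Big|\,|\mu(y)|\,dy\le C,\qquad\int_{D_a}\frac{|\mu(y)|}{|x-y|}\,dy\le\frac C{r(x)}.
\]
With \eqref{e.mass}, this gives $g_a=n_a\log(\delta/r)+O(1)$ and $|\nabla g_a|\le C/r$ in $D_a$. The first two claims follow. The third follows from
\[
\Delta\bpsi=-h+\Big(1-\sum_a\zeta_a\Big)\mu+\sum_a\big(2\nabla\zeta_a\cdot\nabla g_a+g_a\Delta\zeta_a\big).\qedhere
\]
\end{proof}

It remains to fix the scale and the sign of the corrector.

\begin{lemma}\label{l.scale}
We have $\delta\ge c\ell$. For each $a\in Z$, $n_a=1$ and $|\bpsi-\bpsi(a)|\le C$ in $D_a$.
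\end{lemma}

\begin{proof}
Let $R\ge2$ be a large constant, chosen before $b_0$. Constants that depend on $R$ are written $C_R$. Fix $a\in Z$ and put $f=n_a(\bpsi(a)-\bpsi)$. By Lemma \ref{l.corrector},
\begin{equation}\label{e.center}
n_a\bpsi(a)=n_a\psi(a)+\log(\delta/\ep)+O(1).
\end{equation}
So \eqref{e.pair} gives $f(x)\ge-\log(1+|x-a|/\delta)-C$ outside the discs $D_{a'}$, $a'\in Z$. The maximum principle extends this bound to the discs.

Suppose that $\dist(a,\partial\Omega)\le2R\delta$. Outside $\Omega$ the function $f$ equals the constant $k=n_a\bpsi(a)$, and $k\ge\frac12\log(\delta/\ep)-C_R$ by \eqref{e.center} and \eqref{e.single}. We have $\Delta\min(f,k)\le C\delta^{-2}$ in $\R^2$ and $f(a)=0$. Hence the mean of $\min(f,k)$ over $B_{4R\delta}(a)$ is at most $C_R$. A fixed proportion of this disc lies outside $\Omega$, and $\min(f,k)\ge-C_R$ on the rest. Thus $k\le C_R$, which is false for large $\delta/\ep$.

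Therefore $B_{2R\delta}(a)\subset\Omega$, and Harnack's inequality gives $|f|\le C_R$ in $B_{(R+1)\delta}(a)$. If this disc contained a zero $a'$ of degree $-n_a$, then \eqref{e.center} at $a$ and $a'$ would give $|\psi(a)-\psi(a')|\ge2\log(\delta/\ep)-C_R$, contradicting \eqref{e.pair}. So all zeros in this disc have degree $n_a$.

Since $\Delta\psi=\mu-h$, the mean of $\psi-\psi(a)$ over $\partial B_{R\delta}(a)$ equals
\[
\frac1{2\pi}\int\log_+\frac{R\delta}{|y-a|}\,\mu(y)\,dy-J,\qquad J:=\frac1{2\pi}\int\log_+\frac{R\delta}{|y-a|}\,h(y)\,dy .
\]
Here $J$ is comparable to $(R\delta/\ell)^2$. We evaluate the first term up to an error $C_R(\ep/\delta)^{1/2}\le1$, using \eqref{e.mass} and Lemma \ref{l.decay}. The disc $D_a$ contributes $g_a(a)+n_a\log R=n_a\log(R\delta/\ep)+O(1)$. Another disc $D_{a'}$ contributes $n_a\log_+(R\delta/|a'-a|)$, because the kernel is $C/\delta$-Lipschitz there. The complement of the discs contributes only to the error. By \eqref{e.pair} the mean has modulus at most $\log(R\delta/\ep)+C$. Therefore
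\begin{equation}\label{e.jensen}
\sum_{a'\ne a}\log_+\frac{R\delta}{|a'-a|}\le C_1+n_aJ,
\end{equation}
with $C_1$ independent of $R$.

Take $\log R\ge2C_1$. If $\delta<\ell$, then $\delta$ is the distance between two zeros, and \eqref{e.jensen} at one of them gives $(R\delta/\ell)^2\ge c\log R$. This inequality is also true if $\delta=\ell$. Hence $J\ge c\log R>C_1$ at every zero if $R$ is large, and \eqref{e.jensen} forces $n_a=1$. Fixing such an $R$ proves the lemma.
\end{proof}

We summarize what will be used below:
\begin{equation}\label{e.summary}
\bpsi=\psi+\log(\ell/r)+O(1),\qquad|\nabla(\bpsi-\psi)|\le C/r,\qquad|\Delta\bpsi|\le CH\quad\text{in }\Omega,
\end{equation}
\begin{equation}\label{e.height}
\bpsi=\psi(a)+2\Theta+O(1)\quad\text{in }D_a .
\end{equation}

\section{$L^\infty$ Estimates for the Induced Field}\label{s.Linfty}

We now compare $\bpsi$ with $\psi_0:=H-h_0=\Theta-Hw_t$. Put $h_*:=H-\Theta$, so that $cH\le h_*\le H$. Then $0\le\psi_0\le\Theta$, $|\Delta\psi_0|\le H$, and
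\begin{equation}\label{e.two}
-\Delta\psi_0+\psi_0=H-h_*\mathbf 1_{\Lambda_t},\qquad-\Delta\psi+\psi=H-\mu .
\end{equation}
The comparison is governed by the single number
\[
M:=\max\{1,\ \|\psi\|_{L^\infty}-\Theta\}.
\]
Indeed $\psi\le\Theta+M$ replaces the obstacle constraint. The bound $\psi\ge-\Theta-M$ replaces the contact condition, since together with \eqref{e.height} it gives
\begin{equation}\label{e.contact}
\bpsi\ge\Theta-M-C\quad\text{in }D_a,\ a\in Z.
\end{equation}
For the moment we only know, from \eqref{e.single}, that
\begin{equation}\label{e.crude}
M\le\tfrac14\log H+C.
\end{equation}

\begin{lemma}\label{l.compare}
We have $|\bpsi-\psi_0|\le M+C$ in $\Omega$, and $Hw_t\le2M+C$ in each disc $D_a$.
\end{lemma}

\begin{proof}
Let $\kappa=e^{-\Theta/2}$, so that $\kappa\Theta\le1$. By Lemma \ref{l.decay}, for any fixed $c>0$ and small $b_0$,
\begin{equation}\label{e.smallmu}
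|\mu|\le Ce^{-\Theta}H\le\kappa H\quad\text{wherever }r\ge c\ell .
\end{equation}

By \eqref{e.two} and \eqref{e.smallmu}, the function $\psi-(1-\kappa)\psi_0$ is a supersolution of $-\Delta+1$ outside the discs $D_a$. It vanishes on $\partial\Omega$, and by \eqref{e.contact} it is at least $-M-C$ on each $\partial D_a$. Hence $\bpsi=\psi\ge\psi_0-M-C$ outside the discs. Inside them the lower bound for $\bpsi$ follows from \eqref{e.contact}.

Next suppose that $f=\psi-(1+\kappa)\psi_0$ has a positive maximum, attained at $x\in\Omega$. We claim that $r(x)\ge c\ell$. This is clear unless $|x-a|\le\delta/16$ for some $a\in Z$. In that case $\psi=\bpsi$ on $\partial B_{3\delta/8}(x)$, and \eqref{e.summary} shows that the mean of $f$ over this circle is at least
\[
\bpsi(x)-(1+\kappa)\psi_0(x)-C\ge f(x)+\log(\ell/r(x))-C.
\]
The mean is at most $f(x)$, which proves the claim. If $x\notin\Lambda_t$, then
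\[
0<(-\Delta f+f)(x)=-\mu(x)-\kappa H\le0
\]
by \eqref{e.smallmu}, which is absurd. So $x\in\Lambda_t$ and $f(x)\le M$. We conclude that $\psi\le\psi_0+M+1$ in $\Omega$. This bounds $\bpsi-\psi_0$ from above outside the discs, and inside them we apply the maximum principle with $|\Delta(\bpsi-\psi_0)|\le CH$.

Finally, in $D_a$ we have $Hw_t=\Theta-\psi_0\le\Theta-\bpsi+M+C\le2M+C$ by \eqref{e.contact}.
\end{proof}

\subsection{Screening an extra vortex}
The logarithm in \eqref{e.crude} comes from the energy of an inserted vortex between the scales $\ell$ and $1$. Displacing the configuration by a small field $X$ has, to leading order, the effect of adding $hX^\perp$ to the vector potential. We choose $X$ so that this term cancels the phase gradient of the inserted vortex at those scales.

\begin{proposition}\label{p.screen}
If $t$ is $\eta$-regular, then $M\le C$.
\end{proposition}

\begin{proof}
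We may assume that $M$ exceeds a large constant. Put $R=M\ell$. By \eqref{e.crude} we may also assume that $M^2\ell\le\eta/8$.

\emph{Step 1: a sector.} Choose the origin so that $\sigma\psi(0)=\Theta+M$ with $\sigma\in\{1,-1\}$. If $\sigma=1$, then Lemma \ref{l.compare} and \eqref{e.summary} give $Hw_t(0)\le C$. If $\sigma=-1$, then $0$ lies in some $D_a$, because $\psi\ge-M-C$ outside these discs and $\Theta$ is large. In both cases $Hw_t(0)\le CM$, so $\dist(0,\Lambda_t)\le C\sqrt M\ell$ by (R1).

Take the sector given by (R2) at a point of $\Lambda_t$ nearest to $0$. Let $S$ be the sector with vertex $0$, a parallel axis, and radius and opening angle $\eta/2$. Let $\Sigma$ be the $\ell$-neighborhood of $S\setminus B_R(0)$. Since $R$ is much larger than $\sqrt M\ell$, the $\ell$-neighborhood of $\Sigma$ lies in the original sector, and hence in $\Lambda_t$. There $|\bpsi-\Theta|\le CM$. Interior gradient estimates, \eqref{e.summary} and Lemma \ref{l.decay} give
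\begin{equation}\label{e.onSigma}
|h-h_*|\le CM+\log(\ell/r),\qquad|j|\le CM/r,\qquad e(u,A)\le CM^2/r^2\qquad\text{in }\Sigma .
\end{equation}
For the last bound, use $|\nabla_Au|^2=|\nabla\rho|^2+\rho^{-2}|j|^2$ where $\rho\ge\frac12$, and $r\le C\ep$ elsewhere.

\emph{Step 2: the competitor.} Let $\vartheta$ be the polar angle of $z$. Choose a smooth $2\pi$-periodic function $p$ such that $1+p'$ is supported in the directions of $S$. Choose also a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Set
\begin{gather*}
\varphi=\sigma\big(\vartheta+\zeta(2|z|/R)\,p(\vartheta)\big),\qquad v=\min(1,|z|/\ep)\,e^{i\varphi},\\
F=\zeta(4|z|/\eta)\nabla\varphi,\qquad Y=\nabla\varphi-F .
\end{gather*}
Outside $B_R(0)$ the field $Y$ is supported in $S$, and $|Y|+|z||\nabla Y|\le C/|z|$ everywhere. The function $\curl F$ is bounded and is supported in $S\setminus B_{\eta/4}(0)$. Moreover $\curl(|v|^2Y)+\curl F=2\sigma\ep^{-2}\mathbf 1_{B_\ep(0)}$. By \eqref{e.parts} and the Lipschitz bound on $\psi$,
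\begin{equation}\label{e.gain}
\int_\Omega j\cdot|v|^2Y-\int_\Omega\psi\curl F=-2\pi(\Theta+M)+O(1).
\end{equation}

Define $X_0$ by $h_*X_0^\perp=\zeta(|z|/R)Y$, and make it constant near each vortex:
\[
X:=X_0+\sum_{a\in Z}\zeta_a\,(X_0(a)-X_0).
\]
This field is smooth, is supported in $\Sigma$, and satisfies
\begin{equation}\label{e.X}
|X|\le\frac{C\ell^2}{|z|},\qquad|\nabla X|\le\frac{C\ell^2}{|z|^2},\qquad|X-X_0|\le\frac{C\ell^3}{|z|^2}.
\end{equation}
On $\Sigma$ we have $|z|\ge R/2$, so $|X|\le C\ell/M$ and $|\nabla X|\le C/M^2$. For $\alpha\in[0,1]$ the map $\Phi_\alpha=\mathrm{id}+\alpha X$ is therefore a diffeomorphism of $\Omega$. It preserves $\Sigma$, moves points by at most $\ell$, and has Jacobian in $[\frac12,2]$. Write $\Phi=\Phi_1$ and $\Phi^*A=(\nabla\Phi)^T(A\circ\Phi)$. Differentiating $\Phi_\alpha^*A$ in $\alpha$ shows that $\Phi^*A=A+\nabla\phi+\beta$, where
\[
\phi:=\int_0^1(A\circ\Phi_\alpha)\cdot X\,d\alpha,\qquad\beta:=\int_0^1(h\circ\Phi_\alpha)\,(\nabla\Phi_\alpha)^TX^\perp\,d\alpha .
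\]
Our competitor is
\[
\tilde u:=(uve^{i\phi})\circ\Phi^{-1},\qquad\tilde A:=A+(\Phi^{-1})^*F .
\]
Its pull-back by $\Phi$ is gauge equivalent to $(u_1,A_1):=(uv,A+F+\beta)$.

\emph{Step 3: the energy balance.} Let $T_{ik}=\langle\partial_i^Au,\partial_k^Au\rangle-e(u,A)\delta_{ik}$, and let $T_1$ be the same tensor for $(u_1,A_1)$. Changing variables by $\Phi$ gives
\begin{equation}\label{e.inner}
E(\tilde u,\tilde A)=E(u_1,A_1)-\int_\Omega T_1:\nabla X+O\Big(\int_\Omega|\nabla X|^2e(u_1,A_1)\Big).
\end{equation}
Apply the same construction with $v=1$, $F=0$ and a small multiple of $X$, of either sign. The magnetic energy does not change, so the first variation of $E$ vanishes:
\begin{equation}\label{e.stationary}
-\int_\Omega T:\nabla X=\int_\Omega j\cdot hX^\perp .
\end{equation}
Since $|v|=1$ on the support of $\beta$, inequality \eqref{e.split} reads
\begin{equation}\label{e.product}
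E(u_1,A_1)-E(u,A)\le E(v,F+\beta)+\int_\Omega j\cdot(|v|^2Y-\beta).
\end{equation}
The magnetic energy of the competitor exceeds that of $(u,A)$ by
\begin{equation}\label{e.magnetic}
\int_\Omega\frac{(\curl F)^2}{2\det\nabla\Phi}-\int_\Omega(\psi\circ\Phi)\curl F\le C-\int_\Omega(\psi\circ\Phi)\curl F .
\end{equation}
Now combine $G(\tilde u,\tilde A)\ge G(u,A)$ with \eqref{e.gain} and \eqref{e.inner}--\eqref{e.magnetic}. The result is
\begin{equation}\label{e.balance}
2\pi(\Theta+M)\le E(v,F+\beta)+C(1+I_1+I_2+I_3),
\end{equation}
where
\begin{gather*}
I_1=\int_\Sigma|j|\,|\beta-hX^\perp|,\qquad I_2=\int_\Sigma|T_1-T||\nabla X|+|\nabla X|^2e(u_1,A_1),\\
I_3=\int_\Sigma|\psi\circ\Phi-\psi|\,|\curl F| .
\end{gather*}

\emph{Step 4: the error terms.} Put $m=|h-h_*|+\int_0^1|h\circ\Phi_\alpha-h_*|\,d\alpha$. By Lemma \ref{l.scale}, a disc of radius $C\ell$ contains a bounded number of zeros. So \eqref{e.onSigma} gives, for every square $Q$ of side $\ell$,
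\begin{equation}\label{e.cells}
\int_{Q\cap\Sigma}m^3\le CM^3\ell^2,\qquad\int_{Q\cap\Sigma}|j|^{3/2}\le C(M/\ell)^{3/2}\ell^2 .
\end{equation}
We estimate integrals over $\Sigma$ by H\"older's inequality on the squares of a grid of mesh $\ell$. On each square that meets $\Sigma$, $|z|$ varies by a bounded factor. From \eqref{e.X} and $h\le CH$,
\begin{equation}\label{e.beta}
|\beta-hX^\perp|+|\beta-h_*X^\perp|\le C\Big(\frac{m\ell^2}{|z|}+\frac{\ell^2}{|z|^3}\Big).
\end{equation}
Therefore
\[
I_1\le C\int_{R/2}^1\frac M\ell\Big(\frac{M\ell^2}\tau+\frac{\ell^2}{\tau^3}\Big)\tau\,d\tau\le CM^2\ell+C\frac{M\ell}R\le C .
\]

Let $W=Y-\beta$, so that $|\nabla_{F+\beta}v|^2=|\nabla|v||^2+|v|^2|W|^2$. We have $|W|=1/|z|$ in $B_{R/2}(0)$ and $|W|\le C/|z|$ everywhere. Outside $B_{2R}(0)$ we have $Y=h_*X_0^\perp$. There $W$ is supported in $\Sigma$, and $|W|\le C\ell/|z|^2+Cm\ell^2/|z|$ by \eqref{e.X} and \eqref{e.beta}. Thus
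\[
E(v,F+\beta)\le\pi\log\frac R\ep+C+C\frac{\ell^2}{R^2}+CM^2\ell^4\log\frac1\ell\le2\pi\Theta+\pi\log M+C .
\]

On the support of $\nabla X$ we have $r\ge c\ell$, $|v|=1$ and $\nabla_{A_1}u_1=v(\nabla_Au+iuW)$. By \eqref{e.onSigma}, it follows that $e(u_1,A_1)\le CM^2/\ell^2$ and $|T_1-T|\le CM/(\ell|z|)$ there. Hence
\[
I_2\le C\int_{R/2}^1\Big(\frac{M\ell}{\tau^3}+\frac{M^2\ell^2}{\tau^4}\Big)\tau\,d\tau\le C .
\]
On the support of $\curl F$ we have $|X|\le C\ell^2$. Since $|\nabla\psi|=|j|$, we get $I_3\le C\ell^2\int_\Sigma|j|\le CM\ell\le C$ from \eqref{e.cells}.

Inserting these bounds in \eqref{e.balance} leaves $2\pi M\le\pi\log M+C$, so $M\le C$.
\end{proof}

Since $h-h_0=\psi_0-\psi$, estimate \eqref{e.main2} follows from Proposition \ref{p.screen}, Lemma \ref{l.compare} and \eqref{e.summary}.

\subsection{Non-degeneracy}
Above the scale $\ell$, the induced field grows quadratically wherever there is no vortex. This fact needs no regularity of $\Gamma_t$.

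\begin{lemma}\label{l.nondegen}
If $B_\tau(x)\subset\Omega$ and $\dist(x,Z)\ge\tau+\ell$, then
\[
\sup_{B_\tau(x)}h\ge h(x)+c\,\tau^2/\ell^2 .
\]
Consequently, every disc of radius at least $C\sqrt M\ell$ that is contained in $\Lambda_t$ meets $Z$.
\end{lemma}

\begin{proof}
In $B_\tau(x)$ we have $\Delta h=h-\mu\ge cH$, by Lemma \ref{l.pair} and \eqref{e.smallmu}. The first claim is the maximum principle for $h-\frac c4H|\cdot-x|^2$. If moreover $B_\tau(x)\subset\Lambda_t$, then $|h-h_*|\le M+C$ in this disc by Lemma \ref{l.compare}. Hence $\tau^2\le CM\ell^2$.
\end{proof}

\section{Distance Estimates for the Vortex Set}\label{s.distance}

We now finish the proof of Theorem \ref{t.main} and then verify its hypothesis. We use two classical facts about \eqref{e.obstacle}; see \cite{Caf}. If $x\in\overline{\{w_t>0\}}$ and $B_\tau(x)\subset\Omega$, then
\begin{equation}\label{e.wnondegen}
\sup_{B_\tau(x)}w_t\ge\tfrac14(1-t)\tau^2 .
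\end{equation}
If $x\in\Lambda_t$ and $B_{2\tau}(x)\subset\Omega$, then
\begin{equation}\label{e.wgrowth}
\sup_{B_\tau(x)}w_t\le C\tau^2 .
\end{equation}

\begin{proposition}\label{p.set}
If $t$ is $\eta$-regular, then $c\ell\le\dH(Z,\Lambda_t)\le C\ell$.
\end{proposition}

\begin{proof}
We have $M\le C$ by Proposition \ref{p.screen}. For $a\in Z$, Lemma \ref{l.compare} and (R1) give
\[
\eta\dist(a,\Lambda_t)^2\le w_t(a)\le C\ell^2 .
\]
For $x\in\Lambda_t$, the sector in (R2) contains a disc of the radius required in Lemma \ref{l.nondegen}, within distance $C\ell$ of $x$. Hence $\dist(x,Z)\le C\ell$. For the lower bound, note that $\#Z\le C\ell^{-2}$ by Lemma \ref{l.scale}, while $|\Lambda_t|\ge c$ by (R2). So discs of equal radius centered on $Z$ can cover $\Lambda_t$ only if that radius is at least $c\ell$.
\end{proof}

\begin{proposition}\label{p.boundary}
Let $0<t'\le1/(2\lambda_0)$, and suppose that $Z\neq\emptyset$ and $\dH(Z,\Lambda_{t'})<K\ell$. Then $\dH(\tilde\Gamma_K,\Gamma_{t'})\le CK\ell$.
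\end{proposition}

\begin{proof}
The set $\tilde\Lambda_K$ contains $\Lambda_{t'}$ in its interior, and it lies within distance $2K\ell$ of $\Lambda_{t'}$. So each point of $\tilde\Gamma_K$ lies outside $\Lambda_{t'}$ and within $2K\ell$ of $\Gamma_{t'}$.

Conversely, let $x\in\Gamma_{t'}$ and $\tau>0$. We claim that there is $y$ with $|y-x|\le C\tau$ and $\dist(y,\Lambda_{t'})\ge c\tau$.

\emph{Case 1: $B_{4\tau}(x)\subset\Omega$.} By \eqref{e.wnondegen} there is $y\in\overline{B_\tau(x)}$ with $w_{t'}(y)\ge c\tau^2$. Apply \eqref{e.wgrowth} at a point of $\Lambda_{t'}$ nearest to $y$.

\emph{Case 2: $B_{4\tau}(x)\not\subset\Omega$.} Since $\Omega$ is smooth and bounded, there is $y$ with $|y-x|\le C\tau$ and $\dist(y,\Omega)\ge\tau$.

Take $\tau$ to be a large multiple of $K\ell$. Then $y\notin\tilde\Lambda_K$, and the segment from $x$ to $y$ crosses $\tilde\Gamma_K$.
\end{proof}

These two propositions give \eqref{e.main1}, and Theorem \ref{t.main} is proved. In the next lemma $t$ is a free parameter. Recall that a point of $\Gamma_t$ is regular if a blow-up of $w_t$ there is a half-plane solution.

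\begin{lemma}\label{l.regular}
There are $t_1,\eta>0$, depending only on $\Omega$, such that every $t\in(0,t_1]$ is $\eta$-regular. If $\Lambda_{t_0}\ne\emptyset$ and every point of $\Gamma_{t_0}$ is regular, then there is $\eta>0$ such that all $t$ close to $t_0$ are $\eta$-regular.
\end{lemma}

\begin{proof}
For $B_\tau(x)\subset\Omega$ put $w(y)=w_t(x+\tau y)/((1-t)\tau^2)$, so that $\Delta w=(1+\tau^2w)\mathbf 1_{\{w>0\}}$. Call $w_t$ \emph{flat} in $B_\tau(x)$, in the direction of a unit vector $\mathbf e$, if
\[
\|w-\tfrac12(y\cdot\mathbf e)_+^2\|_{C^1(B_1)}<10^{-5}.
\]
Assume this. Let $\mathbf e'$ be a unit vector with $\mathbf e'\cdot\mathbf e\ge\frac12$, and put $f=\partial_{\mathbf e'}w-w$. Then $f>-\frac1{16}$ in $B_1$. Where $f<0$ we have $w>0$ and $\Delta f=\tau^2f-1\le-1$. If $f(y_0)<0$ for some $y_0\in B_{1/2}$, then $f+\frac14|y-y_0|^2$ violates the minimum principle in $\{f<0\}\cap B_{1/2}(y_0)$. So $\partial_{\mathbf e'}w\ge0$ in $B_{1/2}$.

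It follows that each contact point in $B_{1/16}$ is the vertex of a sector of contact points with radius $\frac14$, axis $-\mathbf e$ and opening angle $2\pi/3$. Also $w(-\mathbf e/32)=0$ by \eqref{e.wnondegen}. So a non-contact point $y\in B_{1/16}$ has distance $d\le\frac18$ from the contact set. Monotonicity and \eqref{e.wnondegen} give
\[
w(y)\ge\sup_{B_{d/4}(y-d\mathbf e/2)}w\ge d^2/64 .
\]
Thus in $B_{\tau/16}(x)$ flatness implies (R1), and (R2) with sectors of radius $\tau/4$.

Suppose that $\Gamma_{t_0}$ is regular. Cover it by finitely many discs $B_{\tau/16}(x)$ such that $w_{t_0}$ is flat in $B_\tau(x)$. Since $w_t\to w_{t_0}$ in $C^1$ as $t\to t_0$, flatness persists for $t$ near $t_0$. At a point outside these discs, either $w_{t_0}\ge c$, or $w_{t_0}$ vanishes in a disc of fixed radius. By uniform convergence and \eqref{e.wnondegen}, the same alternative holds for $w_t$. This proves the second claim.

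Now let $t\to0$, and write $d(x)=\dist(x,\partial\Omega)$. Since $w_t\le t$, \eqref{e.wnondegen} shows that $w_t=0$ where $d\ge3\sqrt t$. Let $x\in\partial\Omega$ have inner normal $\mathbf n$. Then $t^{-1}w_t(x+\sqrt t\,y)$ converges to $\frac12(\sqrt2-y\cdot\mathbf n)_+^2$ in $C^1_{\rm loc}$, uniformly in $x$. Indeed the limiting problem in the half-plane has only one bounded solution, because the modulus of the difference of two solutions is subharmonic. For small $t$ we draw three conclusions:
\begin{itemize}
\item $w_t\ge ct$ where $d\le(\sqrt2-\frac1{16})\sqrt t$;
\item $w_t=0$ where $d\ge(\sqrt2+\frac1{16})\sqrt t$, by \eqref{e.wnondegen};
\item $w_t$ is flat in $B_{\sqrt t}(x)$, in the direction $-\nabla d(x)$, whenever $d(x)=\sqrt{2t}$.
\end{itemize}
Together they give (R1). For (R2), it suffices to consider a contact point in a fixed collar of $\partial\Omega$, and a ray from it that makes a small angle with $\nabla d$. Along the ray, $d$ increases at rate at least $\frac34$ over a length depending only on $\Omega$. The ray stays in $\Lambda_t$ over the length $\sqrt t/4$, and by then it lies in the region of the second item. This proves (R2).
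\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
(i) Take $\lambda_0=\lambda_1=\max\{1,1/(2t_1)\}$. Then $t\le t_1$, and Lemma \ref{l.regular} applies.

(ii) If $\Omega$ is convex, then $\Lambda_{t_0}$ is convex \cite{DM}. It has positive measure, since for $\lambda>\lambda_\Omega$ the unconstrained solution violates the obstacle. So it has positive density at each boundary point, and all these points are regular \cite{Caf}.

Now let $\Gamma_{t_0}$ be regular, and take $\lambda_0=\lambda$. We have $t_0-t=\log H/(4H)\to0$, so Theorem \ref{t.main} applies by Lemma \ref{l.regular}. Let $f=w_{t_0}-w_t$. The description of $t-w_t$ as a largest subsolution gives $0\le f\le t_0-t$. In particular $\Lambda_{t_0}\subset\Lambda_t$, and $f=0$ on $\Lambda_{t_0}$. In $\Omega\setminus\Lambda_{t_0}$ we have $\Delta f\ge-(t_0-t)$, and by (R2) this set satisfies a uniform exterior cone condition. The boundary H\"older estimate gives $f\le C(t_0-t)\dist(\cdot,\Lambda_{t_0})^\alpha$ for some $\alpha\in(0,1)$. On $\Lambda_t$ we also have $f=w_{t_0}\ge\eta\dist(\cdot,\Lambda_{t_0})^2$. Hence
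\[
\dH(\Lambda_t,\Lambda_{t_0})\le C(t_0-t)^{1/(2-\alpha)}=o(\ell).
\]
So Proposition \ref{p.set} holds with $t_0$ in place of $t$, and Proposition \ref{p.boundary} applies with $t'=t_0$.

(iii) Take $\lambda_0\in(\frac12,\lambda)$. Lemma \ref{l.compare} and \eqref{e.crude} give $w_t\le C\log H/H$ on $Z$. Since $w_t\to w_{t_0}$ uniformly, the first assertion follows. Next fix a disc in $\Lambda_{t_0}$. By \eqref{e.wnondegen}, the concentric disc of half the radius lies in $\Lambda_t$ for small $\ep$. It meets $Z$ by Lemma \ref{l.nondegen}, because $\sqrt M\ell\to0$.
\end{proof}

\section{Gradient Estimate and the Number of Vortices}\label{s.gradient}

The estimate \eqref{e.main2} also controls the supercurrent $j=-\nabla^\perp h$. Integrating across the vortex-free layer along $\partial\Omega$ then counts the vortices.

\begin{proposition}
Under the assumptions of Theorem \ref{t.main},
\[
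|\nabla h-\nabla h_0|\le\frac Cr\quad\text{in }\Omega,\qquad\text{and}\qquad\Big|\#Z-\frac{(H-\Theta)|\Lambda_t|}{2\pi}\Big|\le C\sqrt{\frac H\Theta}.
\]
In particular the error in the number of vortices is bounded when $H=O(|\log\ep|)$.
\end{proposition}

\begin{proof}
The function $\bpsi-\psi_0$ is bounded by $C$, has Laplacian bounded by $C\ell^{-2}$, and vanishes on $\partial\Omega$. So its gradient is at most $C/\ell$, and the first estimate follows from \eqref{e.summary}.

Let $d=\dist(\cdot,\partial\Omega)$ and $d_0=c\sqrt t=c\ell\sqrt\Theta$, with $c$ small. The function $2(d_0-d)_+^2$ is at most $t$ on $\partial\Omega$, and its Laplacian is at least $2$ where it is positive. Since $\Delta w_t\le1$, it lies below $w_t$. Hence $d\ge d_0$ on $\Lambda_t$. Since $\Theta$ is large, Proposition \ref{p.set} shows that $r=\ell$ in the strip $\{d\le d_0/2\}$.

Take $f\in C_c^\infty(\Omega)$ equal to $1$ outside this strip, with $|\nabla^kf|\le Cd_0^{-k}$ for $k\le2$. Integrate the phase gradient $\rho^{-2}j+A$ against $-\nabla^\perp f$, and test $-\Delta h_0+h_0=h_*\mathbf 1_{\Lambda_t}$ with $f$. By Lemma \ref{l.scale} this gives
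\[
2\pi\,\#Z=\int_\Omega\rho^{-2}\nabla h\cdot\nabla f+hf,\qquad h_*|\Lambda_t|=\int_\Omega\nabla h_0\cdot\nabla f+h_0f .
\]
Subtracting,
\[
2\pi\,\#Z-h_*|\Lambda_t|=\int_\Omega(h-h_0)(f-\Delta f)+\int_\Omega(\rho^{-2}-1)\nabla h\cdot\nabla f .
\]
By \eqref{e.main2} we have $|h-h_0|\le C$ in the strip. Since $\#Z\le C\ell^{-2}$, we also have $\|h-h_0\|_{L^1(\Omega)}\le C$. So the first integral is $O(1/d_0)$. By Lemma \ref{l.decay} the second has modulus at most $C\ep^{-1}(\ep/\ell)^{5/2}=C\ell^{-1}e^{-3\Theta}\le C/d_0$. As $1/d_0=C\sqrt{H/\Theta}$, the proof is complete.
\end{proof}

\end{document}
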